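# Separating Data Streams from $t$-Player Communication, for Every $t$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Space lower bounds for data streams are usually proved by dividing the stream among $t$ players and bounding their communication. We show that for multi-pass algorithms this method can be exponentially far from the truth, for all $t$ at once. We give a total Boolean function on $n$ bits that has, for every $t$ and every partition of the bits among $t$ players, a deterministic blackboard protocol with $O(\log^4 n)$ bits per player. Yet every randomized algorithm with $P$ passes and $s$ bits of memory needs $Ps=\Omega(\sqrt n/\log n)$, in every arrival order, including a random one. The exponent $1/2$ is optimal for such a separation.

As an application, deciding whether a tournament on $M$ vertices has a sink requires $Ps=M^{\Omega(1)}$, although $O(\log^2M)$ bits per player suffice under every partition of the edges. We also show that for one pass and total symmetric functions, $\widetilde\Theta(n/s)$ players always suffice, and are sometimes needed, to prove a randomized space lower bound of order $s$.

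## 1 Introduction

Suppose that a streaming algorithm computes a function $f$ with $P$ passes and $s$ bits of memory. Then $t$ players, each holding one piece of the stream, can also compute $f$. Whenever the algorithm leaves a piece, its owner writes the memory contents on a blackboard. If $C_t$ is the randomized $t$-player communication complexity of $f$, it follows that

$$Ps\ \ge\ C_t/t. \tag{1}$$

Most known space lower bounds come from this inequality or from its bounded-round version.

Du, Mitzenmacher, Woodruff and Yang [7] asked how much this step loses, and how many players one should use, when the input may be split in the worst possible way. For one pass they found two cases in which little is lost. The deterministic space of a total symmetric function equals its two-player one-way complexity up to an additive logarithm. The randomized space on a product distribution exceeds the two-player complexity by at most a logarithmic factor. Their example of a large gap is multi-player set disjointness. That is a promise problem, and (1) does give a polynomial bound for it once enough players are used.

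This leaves the general question open: *for a total function, is there always some number of players, and some partition, for which (1) is roughly tight?*

One might expect so, at least for deterministic computation. Draisma, Kushilevitz and Weinreb [6] separated three players from two for randomized protocols. They also showed that a superpolynomial deterministic separation, with a constant number of players, would refute the log-rank conjecture for tensors. Some multi-pass bounds do exploit more than the amount of communication, but they typically depend on one particular order. For example, checking well-parenthesized strings is hard with a few left-to-right passes [3] and easy with two passes in opposite directions [11]. Memory lower bounds for learning [14] also go beyond (1), but concern statistical problems.

### 1.1 Our Results

We answer the question in the negative. Theorem 4.1 gives a total function $f:\{\pm1\}^n\to\{0,1\}$ with two properties.

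- For every $t$ and every partition of the variables, $t$ players can compute $f$ **deterministically** in $O(\log^2n)$ rounds, with messages of $O(\log^2 n)$ bits.
- Every **randomized** streaming algorithm for $f$ has $Ps=\Omega(\sqrt n/\log n)$. This holds in every arrival order and in random order, and each pass may run in either direction.

Thus (1) never gives more than $O(\log^4n)$ for $f$. Bounding the number of rounds does not help once $P$ exceeds $O(\log^2 n)$. In particular, the deterministic one-pass equivalence of [7] has no multi-pass analogue for total functions of $n$ bits. The gap is optimal up to logarithmic factors, because any function with such protocols can be computed with $\widetilde O(\sqrt n)$ space and polylogarithmically many passes (Proposition 3.2).

As in [6, 7], the partition of the variables is fixed before the inputs are chosen. Our result does not settle the deterministic question of [6], since the blackboard cost of $f$ stays small.

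#### 1.1.1 Data Stream Lower Bounds

The function above is obtained by the probabilistic method, but a natural graph problem behaves in the same way. A *sink* in a tournament is a vertex all of whose edges point into it. Chakrabarti, Ghosh, McGregor and Vorotnikova [4] find the sink of an *acyclic* tournament with logarithmically many passes and polylogarithmic space. In an arbitrary tournament on $M$ vertices, two players can find the sink with $O(\log^2M)$ bits, as shown by Mande, Paraashar, Sanyal and Saurabh [12].

We prove that streaming algorithms for arbitrary tournaments need $Ps=\Omega(M^{1/200})$ (Theorem 5.1). We have not optimized the exponent. To our knowledge, no polynomial space bound was known for this problem with polylogarithmically many passes.

#### 1.1.2 One-Way Communication

We also treat the one-pass randomized setting of [7] without the assumption of a product distribution. Theorem 6.1 gives a total symmetric function of $n$ tokens whose space complexity is $\Theta(d\log n)$, although up to $n/d$ players can compute it one-way with $O(\log n)$-bit messages. This number of players is the largest possible, up to a constant factor. Here the tokens may be dealt to the players in any way, even one that depends on the input. The construction is elementary and extends the idea of [6] of choosing a random function from a family that is easy for two players.

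We leave open whether a total symmetric function of a multiset can have cheap *deterministic* protocols and still be hard for multi-pass streams.

### 1.2 Technical Overview

Our function is a random DNF with $N$ terms, each of which uses a $p\approx\sqrt{(\log N)/n}$ fraction of the variables. At this density any two terms contradict each other, so at most one is true. A $t$-player version of Yannakakis's protocol for Clique versus Independent Set [15] then finds the true term with $O(\log^2N)$ bits per player.

For the lower bound, we show that an algorithm cannot tell a uniform input from an input in which one of the $N$ terms has been planted. The existence of the protocols rules out the usual arguments. No single cut of the stream is hard, and the full sequence of memory states can reveal the planted term.

Suppose first that we plant a *fresh* random term, rather than one of the $N$ fixed terms. By hypercontractivity, an event of probability $2^{-b}$ hardly notices this when $pb\ll1$. Moreover, its probability after planting is very close to a low-degree polynomial in the term, namely its truncated Fourier expansion. That polynomial is therefore almost nonnegative. There are few low-degree polynomials, so for large enough $N$ they are all still almost nonnegative on the $N$ fixed terms. This is our only use of the random choice.

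On the fixed terms the truncation can be far from the true probability, as it is for the event $f=0$. We show that this cannot happen for a streaming algorithm. We write the algorithm as a product of nonnegative matrices, one for each variable. The truncated probabilities of its prefixes and suffixes almost obey the same one-step recurrences as the true ones. Errors in the prefixes could still be amplified by later steps, since a later state may be correlated with the planted term. To avoid this we track only the amount by which the true prefix probability *falls short* of its truncation, and we weight this shortfall by the *truncated* suffix probability. The weighted shortfall grows very little at each step. The argument needs each step to read a single variable, which is why it does not apply to protocols.

Two ingredients have well-known precedents. Truncating a planted likelihood ratio to low degree is used for linear programs [5] and in pseudo-calibration [1]. Following a truncated Fourier expansion along a read-once program is due to Forbes and Kelley [8]. Lower bounds for negating unambiguous automata and circuits are also related; see [9, 2] and their references. Those results concern exact representations and do not apply to bounded-error algorithms.

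## 2 Preliminaries

Logarithms are to base 2. We write $y_+=\max(y,0)$ and $y_-=\max(-y,0)$. These operations, absolute values and inequalities apply entrywise to vectors and matrices.

**Protocols.** The variables are partitioned into publicly known sets $V_1,\dots,V_t$, and player $j$ sees the variables in $V_j$. In each *round* of a blackboard protocol, players $1,\dots,t$ in turn write a message that everyone sees. In a *one-way* protocol, each player sends a single message to the next player only, and the last player gives the output.

**Streams.** The tokens $(i,x_i)$ arrive in some order, which is the same in all passes. Each pass runs forward or backward, as fixed in advance. The algorithm keeps $s\ge1$ bits between tokens. Its transitions may depend on the pass, the position and a free random string. It must be correct with probability at least $2/3$ on every input.

**Terms.** A *term* is a vector $\rho\in\{-1,0,1\}^n$. An input $x\in\{\pm1\}^n$ *satisfies* $\rho$ if $x_i=\rho_i$ whenever $\rho_i\ne0$. Terms $\rho$ and $\sigma$ *conflict at $i$* if $\rho_i=-\sigma_i\neq0$. An *unambiguous DNF* is an OR of terms, any two of which conflict at some coordinate.

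**Fourier expansion.** We identify $g:\{\pm1\}^n\to\mathbb R$ with its multilinear polynomial $\sum_S\hat g(S)\prod_{i\in S}x_i$. For a term $\rho$, the value $g(\rho)$ is the average of $g$ over the inputs satisfying $\rho$. We write $g^{\le\ell}$ and $g^{=\ell}$ for the parts of degree at most $\ell$ and exactly $\ell$, and $\mathbf E g$ for the uniform average.

The hypercontractive inequality [13, Chapters 9–10] states that for $0\le\lambda\le1$,

$$\sum_S\lambda^{|S|}\hat g(S)^2\le\big(\mathbf E|g|^{1+\lambda}\big)^{2/(1+\lambda)}. \tag{2}$$

Hoeffding's inequality [10] states that the average of $N$ independent variables in $[0,K]$ exceeds its mean by $\delta$ with probability at most $\exp(-2N\delta^2/K^2)$.

## 3 Communication Complexity of Unambiguous DNFs

We first extend the two-player protocol of [15] to any number of players.

**Theorem 3.1.** *Let $f$ be an unambiguous DNF with $N$ terms. For every $t$ and every partition, $f$ has a deterministic blackboard protocol with $\lceil\log N\rceil+1$ rounds and messages of $\lceil\log(N+1)\rceil$ bits.*

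*Proof.* The players maintain a public set $W$ of candidates, which initially contains all terms. On his turn, player $j$ considers the terms in $W$ that agree with $x$ on $V_j$. Among them he names one that conflicts, inside $V_j$, with the largest number of terms in $W$. Those conflicting terms are false on $x$, and they are removed from $W$. If he has no term to name, he writes a dummy symbol.

Suppose $x$ satisfies a term $\rho$. Then $\rho$ is never removed. Let $W$ and $W'$ be the candidate sets at the start and end of a round. Player $j$ could have named $\rho$, so he removes at least as many terms as there are terms in $W'$ that conflict with $\rho$ inside $V_j$. Every term of $W'\setminus\{\rho\}$ conflicts with $\rho$ inside some $V_j$. Summing over $j$ gives $|W|-|W'|\ge|W'|-1$, that is,
$$|W'|-1\le(|W|-1)/2.$$
After $\lceil\log N\rceil$ rounds, therefore, $W=\{\rho\}$.

If at this point $|W|\ne1$, the players output $0$. Otherwise they use one more round to check the remaining term. ∎

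The next observation limits the gap that such protocols allow.

**Proposition 3.2.** *Fix an order of the variables and cut it into $t=\lceil\sqrt n\rceil$ consecutive blocks of size at most $t$. If $f$ has an $r$-round protocol for this partition with total communication $ct$, where $c\ge1$, then $f$ has an $r$-pass algorithm with $O(c\sqrt n)$ bits of memory.*

*Proof.* Store the blackboard and the current block, and simulate one round in each pass. ∎

## 4 A Lower Bound for Multi-Pass Streams

We now turn to the main result.

**Theorem 4.1.** *For all sufficiently large $n$ there is a function $f:\{\pm1\}^n\to\{0,1\}$ with the following properties.*

*(a) For every $t$ and every partition, $f$ has a deterministic blackboard protocol with $O(\log^2n)$ rounds and messages of $O(\log^2n)$ bits.*

*(b) For every distribution on arrival orders that is independent of the input, every randomized $P$-pass algorithm for $f$ with $s$ bits of memory has $Ps=\Omega(\sqrt n/\log n)$.*

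*(c) In every fixed order, $f$ has a deterministic algorithm with $O(\log^2n)$ passes and $O(\sqrt n\log^4n)$ bits of memory.*

We work with an integer parameter $\ell$, where $8\le\ell\le\lceil\log n\rceil$, and set

$$N=n^{6\ell},\qquad p=\sqrt{\frac{6\ln N}{n}},\qquad \kappa=10^{-6}n^{-2/\ell},\qquad b=\frac{\kappa}{p},\qquad \eta=\frac1{1000n}.$$

Throughout, $n$ is larger than an absolute constant. Note that

$$b=\Theta\!\left(\frac{n^{1/2-2/\ell}}{\sqrt{\ell\log n}}\right)\qquad\text{and}\qquad b\ge n^{1/5}.$$

Call a function $g:\{\pm1\}^n\to[0,1]$ *dense* if $\mathbf Eg\ge2^{-b}$. For a list $R$ of terms, let $\mathbf E_R$ denote the average over $\rho\in R$, and let $\|h\|_R=(\mathbf E_R\,h(\rho)^2)^{1/2}$.

The proof rests on three lemmas, whose proofs we defer to the end of the section. The first supplies the terms.

**Lemma 4.2.** *There is a list $R$ of $N$ terms such that:*

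1. *any two terms of $R$ conflict;*
2. *for each $i\in[n]$ and each sign, at most $pN$ terms have that sign in coordinate $i$;*
3. *every dense $g$, with mean $\alpha=\mathbf Eg$, satisfies*
$$\|g^{\le\ell}-\alpha\|_R\le\frac{\alpha}{100},\qquad\|g^{=\ell}\|_R\le\eta\alpha,\qquad\|(g^{\le\ell})_-\|_R\le\eta\alpha.$$

Fix such a list $R$. These properties do not refer to the order of the variables. So when an order is fixed, we may rename the variables so that it is $1,\dots,n$.

**Definition.** A *program* consists of state sets $Q_0,\dots,Q_n$, a row vector $A_0\in\{0,1\}^{Q_0}$, a column vector $B_n\in\{0,1\}^{Q_n}$, and matrices $T_i(1),T_i(-1)\in\{0,1\}^{Q_{i-1}\times Q_i}$ for $i\in[n]$. Put
$$A_i(x)=A_0T_1(x_1)\cdots T_i(x_i),\qquad B_i(x)=T_{i+1}(x_{i+1})\cdots T_n(x_n)B_n.$$
We require that every entry $A_{i,m}(x)$ and $B_{i,m}(x)$, and also $g(x)=A_n(x)B_n$, lie in $\{0,1\}$. The program *computes* $g$, and its *width* is $\max_i|Q_i|$.

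**Lemma 4.3.** *For a deterministic $P$-pass algorithm with $s$ bits of memory and a fixed order, the indicator of the event that it outputs $0$ is computed by a program of width at most $2^{3Ps}$.*

**Lemma 4.4.** *If $g$ is computed by a program of width at most $2^{b/2}$, then $\mathbf E_R\,g(\rho)\ge\mathbf Eg-0.03$.*

We record two consequences. Let $\mathcal U$ be the uniform distribution on $\{\pm1\}^n$. Let $\nu$ be the *planted* distribution: choose $\rho\in R$ uniformly, and then choose a uniform input satisfying $\rho$. The mean of $g$ under $\nu$ is $\mathbf E_R\,g(\rho)$. By Lemmas 4.3 and 4.4, every algorithm with $Ps\le b/6$ satisfies

$$\Pr_{x\sim\nu}[\text{output }0]\ \ge\ \Pr_{x\sim\mathcal U}[\text{output }0]-0.03. \tag{3}$$

This holds for each order and each random string, so it also holds on average over them.

Next, fix $\rho\in R$, and let $I$ be a set of coordinates such that $\rho$ conflicts with every other term of $R$ at some coordinate in $I$. By property 2, each coordinate accounts for at most $pN$ of these conflicts. Hence $\rho$ is nonzero on at least $(N-1)/(pN)\ge1/(2p)$ coordinates of $I$, and

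$$\Pr_{x\sim\mathcal U}\big[x_i=\rho_i\text{ for all }i\in I\text{ with }\rho_i\ne0\big]\le2^{-1/(2p)}=o(1/N). \tag{4}$$

The last step uses $1/p=\Omega(\sqrt n/\log n)$ and $\log N=O(\log^2n)$.

*Proof of Theorem 4.1.* Take $\ell=\lceil\log n\rceil$, so that $b=\Omega(\sqrt n/\log n)$ and $\log N=O(\log^2n)$. Let $f$ be the OR of the terms in $R$. It is an unambiguous DNF, so (a) follows from Theorem 3.1, and (c) then follows from Proposition 3.2.

Under $\nu$ we always have $f=1$. Under $\mathcal U$ we have $f=0$ with probability $1-o(1)$, by (4) with $I=[n]$ and a union bound. A correct algorithm thus outputs $0$ with probability at most $1/3$ under $\nu$, and at least $2/3-o(1)$ under $\mathcal U$. By (3), $Ps>b/6$. ∎

### 4.1 Choosing the Terms

*Proof of Lemma 4.2.* Let $\mu$ be the distribution on terms whose coordinates are independent and equal $1,-1,0$ with probabilities $p/2,\ p/2,\ 1-p$. Let $R$ consist of $N$ independent samples from $\mu$. We show that each property holds with probability $1-o(1)$.

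Two samples conflict at a given coordinate with probability $p^2/2$. So they conflict nowhere with probability at most $e^{-np^2/2}=N^{-3}$, and property 1 follows by a union bound. By Hoeffding's inequality, property 2 fails with probability at most $2n\,e^{-Np^2/2}=o(1)$.

We prove property 3 first under $\mu$. Let $g$ be dense with mean $\alpha$. Applying (2) with $\lambda=1/b$, and using $0\le g\le1$, gives
$$\sum_Sb^{-|S|}\hat g(S)^2\le\alpha^{2b/(b+1)}=\alpha^2\cdot\alpha^{-2/(b+1)}\le4\alpha^2.$$
Under $\mu$, distinct multilinear monomials are orthogonal, and a monomial of degree $j$ has second moment $p^j$. Since $p=\kappa/b$ and $\kappa\le1$, we have for every $j$
$$\sum_{|S|\ge j}p^{|S|}\hat g(S)^2\le4\kappa^j\alpha^2.$$
Also $g(\rho)\ge0$ for every term $\rho$, so $(g^{\le\ell}(\rho))_-\le|g(\rho)-g^{\le\ell}(\rho)|$. Taking $j=1$, $j=\ell$ and $j=\ell+1$, we obtain

$$\mathbf E_\mu(g^{\le\ell}-\alpha)^2\le4\kappa\alpha^2,\qquad\mathbf E_\mu(g^{=\ell})^2\le4\kappa^\ell\alpha^2,\qquad\mathbf E_\mu\big((g^{\le\ell})_-\big)^2\le4\kappa^{\ell+1}\alpha^2. \tag{5}$$

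It remains to pass from $\mu$ to $R$. Let $\mathcal P$ be the set of multilinear polynomials of degree at most $\ell$ with coefficients in $[-1,1]$. There are at most $D=n^\ell$ monomials, so $|h(\rho)|\le D$ for every $h\in\mathcal P$ and every term $\rho$. We claim that with probability $1-o(1)$, all $h\in\mathcal P$ satisfy

$$\mathbf E_R\,h^2\le\mathbf E_\mu h^2+\frac{\eta^2}2\qquad\text{and}\qquad\mathbf E_R\,(h_-)^2\le\mathbf E_\mu(h_-)^2+\frac{\eta^2}2. \tag{6}$$

Round each coefficient of $h$ toward zero to a multiple of $\gamma=\eta^2/(16D^2)$. This changes $h$ by at most $D\gamma$ at any term. It therefore changes $h^2$ and $(h_-)^2$ by at most $2D^2\gamma=\eta^2/8$. So it suffices to prove (6) for the rounded polynomials, with $\eta^2/4$ in place of $\eta^2/2$.

There are at most $(33D^2/\eta^2)^D$ rounded polynomials. By Hoeffding's inequality and a union bound, the probability of failure is at most
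$$2\exp\!\left(D\ln\frac{33D^2}{\eta^2}-\frac{N\eta^4}{8D^4}\right).$$
This is $o(1)$, because $N\eta^4/D^5=10^{-12}n^{\ell-4}\ge10^{-12}n^4$, while $\ln(33D^2/\eta^2)=O(\log^2n)$. This proves the claim.

Finally, $|\hat g(S)|\le\alpha$ for all $S$. Thus $(g^{\le\ell}-\alpha)/\alpha$, $\,g^{=\ell}/\alpha$ and $g^{\le\ell}/\alpha$ all belong to $\mathcal P$. Property 3 follows from (5) and (6), since $4\kappa+\eta^2/2\le10^{-4}$ and $4\kappa^\ell\le\eta^2/2$. ∎

### 4.2 From Algorithms to Programs

*Proof of Lemma 4.3.* A state in $Q_i$ is a pair $(z,y)$. The list $z=(z_0,\dots,z_P)$ gives the memory contents at the start and after each pass. The list $y=(y_1,\dots,y_P)$ gives the memory contents when each pass crosses the cut between positions $i$ and $i+1$. There are $2^{(2P+1)s}\le2^{3Ps}$ states.

The matrix $T_i(x_i)$ has a $1$ in position $((z,y),(z',y'))$ exactly when $z=z'$ and the following holds for every pass $j$. If the pass runs forward, reading $x_i$ takes $y_j$ to $y'_j$. If it runs backward, reading $x_i$ takes $y'_j$ to $y_j$.

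The vector $A_0$ checks that $z_0$ is the initial memory, that $y_j=z_{j-1}$ for forward passes, and that $y_j=z_j$ for backward passes. The vector $B_n$ checks that $y_j=z_j$ for forward passes, that $y_j=z_{j-1}$ for backward passes, and that $z_P$ gives output $0$.

Fix $x$ and a state $(z,y)$ at cut $i$. To the left of the cut, a forward pass is determined by $z_{j-1}$ and a backward pass is determined by $y_j$. So at most one path reaches this state from the left, and $A_{i,m}(x)\in\{0,1\}$. The same argument applies to the right of the cut. A complete path must describe the actual computation, and it exists exactly when the output is $0$. ∎

### 4.3 Programs Do Not Detect the Planted Term

*Proof of Lemma 4.4.* We first remove rare states, then bound $g(\rho)$ from below for a single term, and finally average over $R$.

**Removing rare states.** The functions $A_{i,m}$ and $B_{i,m}$ depend on disjoint sets of variables. Hence deleting the state $m\in Q_i$ lowers $\mathbf Eg$ by exactly $\mathbf EA_{i,m}\cdot\mathbf EB_{i,m}$. As long as this product is below $2^{-b}$ for some state, delete that state and recompute.

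Deletions only remove paths. So the result is still a program, and the function it computes is pointwise at most $g$. The total loss in the mean is at most $(n+1)2^{b/2}2^{-b}\le0.01$. If no state remains, then $\mathbf Eg\le0.01$ and we are done. Otherwise it suffices to prove

$$\mathbf E_R\,g(\rho)\ge0.98\,\mathbf Eg \tag{7}$$

for the remaining program. In that program, $g$ and all the functions $A_{i,m}$ and $B_{i,m}$ are dense.

**One term.** Write $T_i(x_i)=\bar T_i+x_i\tilde T_i$, where $\bar T_i=\frac12(T_i(1)+T_i(-1))$ and $|\tilde T_i|\le\bar T_i$. Fix a term $\rho$, and from now on evaluate all polynomials at $\rho$. In particular $T_i$ means $\bar T_i+\rho_i\tilde T_i$, and
$$0\le T_i\le2\bar T_i,\qquad A_i=A_{i-1}T_i\ge0,\qquad g(\rho)=A_nB_n.$$

The polynomials $A_{i-1}$ and $B_i$ do not involve $x_i$. Comparing degrees therefore gives

$$A_i^{\le\ell}=A_{i-1}^{\le\ell}T_i-\rho_iA_{i-1}^{=\ell}\tilde T_i,\qquad B_{i-1}^{\le\ell}=T_iB_i^{\le\ell}-\rho_i\tilde T_iB_i^{=\ell}. \tag{8}$$

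Define the nonnegative vectors
$$\psi_i=(A_i^{\le\ell})_+,\qquad\varphi_i=(B_i^{\le\ell})_+,$$
$$e_i=|A_{i-1}^{=\ell}|\,\bar T_i,\qquad e_i'=\bar T_i\big(|B_i^{=\ell}|+2(B_i^{\le\ell})_-\big).$$

The first identity in (8) gives $A_i^{\le\ell}\le\psi_{i-1}T_i+e_i$. The right side is nonnegative, so

$$\psi_i\le\psi_{i-1}T_i+e_i. \tag{9}$$

Since $\varphi_i=B_i^{\le\ell}+(B_i^{\le\ell})_-$, the second identity gives

$$T_i\varphi_i=B_{i-1}^{\le\ell}+\rho_i\tilde T_iB_i^{=\ell}+T_i(B_i^{\le\ell})_-\ \le\ \varphi_{i-1}+e_i'. \tag{10}$$

Now consider the shortfall $d_i=(\psi_i-A_i)_+$. We have $d_0=0$, and $0\le d_i\le\psi_i$ because $A_i\ge0$. Subtracting $A_i=A_{i-1}T_i$ from (9) gives $d_i\le d_{i-1}T_i+e_i$. Multiplying by $\varphi_i$ and using (10), we get
$$d_i\varphi_i\ \le\ d_{i-1}T_i\varphi_i+e_i\varphi_i\ \le\ d_{i-1}\varphi_{i-1}+\psi_{i-1}e_i'+e_i\varphi_i.$$

Sum this over $i$. Since $\varphi_n=B_n$, $\ A_n\ge\psi_n-d_n$ and $\psi_nB_n\ge g^{\le\ell}(\rho)$, we conclude that

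$$g(\rho)\ \ge\ \psi_nB_n-d_n\varphi_n\ \ge\ g^{\le\ell}(\rho)-\sum_{i=1}^n\big(e_i\varphi_i+\psi_{i-1}e_i'\big). \tag{11}$$

**Averaging over $R$.** The $i$-th summand in (11) equals
$$\sum_{m,m'}\bar T_i(m,m')\Big[\,|A^{=\ell}_{i-1,m}|\,\varphi_{i,m'}+\psi_{i-1,m}\big(|B^{=\ell}_{i,m'}|+2(B^{\le\ell}_{i,m'})_-\big)\Big].$$

Put $\alpha=\mathbf EA_{i-1,m}$ and $\beta=\mathbf EB_{i,m'}$. Property 3 of Lemma 4.2 gives
$$\|\psi_{i-1,m}\|_R\le2\alpha,\qquad\|A^{=\ell}_{i-1,m}\|_R\le\eta\alpha,$$
$$\|\varphi_{i,m'}\|_R\le2\beta,\qquad\|B^{=\ell}_{i,m'}\|_R\le\eta\beta,\qquad\|(B^{\le\ell}_{i,m'})_-\|_R\le\eta\beta.$$
By Cauchy–Schwarz, the average of the bracket over $R$ is at most $2\eta\alpha\beta+6\eta\alpha\beta=8\eta\alpha\beta$. Moreover,
$$\sum_{m,m'}\bar T_i(m,m')\;\mathbf EA_{i-1,m}\;\mathbf EB_{i,m'}=\mathbf Eg.$$

So the whole sum in (11) has average at most $8\eta n\,\mathbf Eg=0.008\,\mathbf Eg$. Property 3, applied to $g$ itself, gives $\mathbf E_R\,g^{\le\ell}(\rho)\ge0.99\,\mathbf Eg$. Together these prove (7). ∎

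## 5 Lower Bound for Sinks in Tournaments

In this problem the stream lists the $\binom M2$ directed edges of a tournament on $M$ vertices, each exactly once. The algorithm must decide whether there is a sink.

**Theorem 5.1.** *For every $t$ and every partition of the vertex pairs among $t$ players, the sink problem has a deterministic blackboard protocol with $O(\log^2M)$ bits per player. There is a fixed order of the vertex pairs in which every randomized $P$-pass algorithm with $s$ bits of memory has $Ps=\Omega(M^{1/200})$.*

*Proof.* The statement that a given vertex is a sink is a term in the edge directions. The terms of two vertices conflict at the edge between them. So the upper bound follows from Theorem 3.1.

For the lower bound, take $\ell=8$ and $n=\lfloor M^{1/48}\rfloor$, so that $N=n^{48}\le M$. Use the terms of $R$ as vertices. For each pair $\{\rho,\sigma\}$, fix a coordinate $i(\rho,\sigma)$ at which the two terms conflict. Given $x\in\{\pm1\}^n$, direct this edge toward the endpoint that agrees with $x$ at that coordinate. Add $M-N$ further vertices. Their edges to $R$ point into $R$, and the edges among them are fixed arbitrarily. None of these vertices is a sink.

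List the edges with $i(\rho,\sigma)=1$ together with all the fixed edges first, then the edges with $i(\rho,\sigma)=2$, and so on. The $i$-th group depends only on $x_i$. A streaming algorithm for the tournament is therefore also a streaming algorithm on $x$, with the same $P$ and $s$.

If $x$ satisfies $\rho$, then $\rho$ is a sink. So under $\nu$ there is always a sink. In general, $\rho$ is a sink only if $x$ agrees with $\rho$ on $I=\{i(\rho,\sigma):\sigma\neq\rho\}$. By (4) and a union bound, under $\mathcal U$ there is a sink with probability $o(1)$. Inequality (3) now forces
$$Ps>b/6=\Omega\big(n^{1/4}/\sqrt{\log n}\big)=\Omega(M^{1/200}).\qquad∎$$

## 6 One-Way Communication for Total Symmetric Functions

We finally consider functions of a multiset of $n$ tokens. In this section the tokens are dealt to the players arbitrarily, and the players share random coins.

**Theorem 6.1.** *Let $n$ be sufficiently large and $12\le d\le n$. There are an alphabet $\Sigma$ with $|\Sigma|\le2n^2$ and a total symmetric function $F:\Sigma^n\to\{0,1\}$ with the following properties.*

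*(a) For $t\le n/d$, it has a one-way $t$-player protocol with messages of $O(\log n)$ bits and error at most $1/n$.*

*(b) For every $t$, it has a one-round blackboard protocol with $O((t+d)\log n)$ bits in total and error at most $1/n$.*

*(c) It can be computed in one pass with $O(d\log n)$ bits. Every randomized algorithm with at most $n$ forward passes needs more than $(d-6)\log n$ bits.*

*Proof.* Fix a prime $q$ with $n<q\le2n$, and let $\Sigma=[n]\times\mathbb F_q$. For a polynomial $u$ over $\mathbb F_q$ of degree less than $d$, let $G_u=\{(i,u(i)):i\in[n]\}$. Let $h$ be a Boolean function on these $q^d$ polynomials, to be chosen below. Define $F=1$ exactly when the input multiset equals $G_u$ for some $u$ with $h(u)=1$.

Let $H:\Sigma\to\mathbb F_q$ be a public random function, and call the sum of $H$ over a multiset its *fingerprint*. The multiplicities in two distinct multisets of size $n$ differ somewhere by a nonzero residue modulo $q$. So their fingerprints agree with probability $1/q$.

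Any $d$ tokens of the input either repeat an index, in which case $F=0$, or determine the only possible $u$. It then suffices to know $h(u)$ and to compare the fingerprints of the input and of $G_u$. This gives all three upper bounds, as follows.

- For (a), the players pass on the running fingerprint of the input. Some player holds at least $d$ tokens. The first such player also sends either a rejection, or $h(u)$ and the fingerprint of $G_u$. The later players forward this.
- For (b), the players write tokens until $d$ are on the blackboard, and each writes the fingerprint of his own tokens.
- For (c), the algorithm stores $d$ tokens and the running fingerprint.

For the lower bound, present $G_u$ in order of index, and let $s=\lfloor(d-6)\log q\rfloor$. On these streams, a deterministic algorithm with $n$ passes and $s$ bits is given by $n^2$ transition tables and an output table. It can be described with
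$$(n^2qs+1)2^s\le q^{d-1}$$
bits.

Choose $h$ uniformly at random. By Hoeffding's inequality, a fixed algorithm agrees with $h$ on at least $2/3$ of the polynomials with probability at most $e^{-q^d/18}$. Since $2^{q^{d-1}}e^{-q^d/18}<1$, there is an $h$ for which no such algorithm does. A randomized algorithm for $F$ with at most $s$ bits would give one, by fixing its coins. ∎

The number of players in (a) is optimal up to a constant factor. Indeed, take any one-way protocol for $t$ equal consecutive blocks, with messages of $c$ bits. Storing one message and one block gives a one-pass algorithm with $c+O(\lceil n/t\rceil\log|\Sigma|)$ bits. So if the one-pass space $S$ is at least a large constant times $\log|\Sigma|$, then some $t=O(n\log|\Sigma|/S)$ already forces a message of $\Omega(S)$ bits.

With $d=\lfloor\sqrt n\rfloor$, parts (a) and (b) give total communication $O(t\log n)$ for every $t$, while the space is $\Theta(\sqrt n\log n)$. Thus for randomized protocols, (1) can be exponentially weak even when the partition is allowed to depend on the input.
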